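# Bulk universality and the bead process under the hypotheses of the central limit theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Huang proved that the bulk eigenvalues of consecutive minors of a Wigner matrix with bounded fourth moments converge to the bead process. We prove this convergence at every bulk energy in three further settings: i.i.d. entries with only a finite variance; real entries of infinite variance in the domain of attraction of the normal law; and Erdős–Rényi graphs with $Np(1-p)\ge(1+\kappa)\log N$, where the constant $1$ is optimal. Outside a set of energies of vanishing measure, the conditions of the central limit theorem alone suffice. This covers Erdős–Rényi graphs whose degree diverges arbitrarily slowly. The results are new even for a single matrix.

## 1. Introduction

Fix $\beta\in\{1,2\}$, and let $\mathbb F=\mathbb R$ or $\mathbb C$ accordingly. Put $\rho(E)=\sqrt{(4-E^2)_+}/2\pi$. Throughout, $(\gamma_a)$ denotes i.i.d. variables with density proportional to $t^{\beta/2-1}e^{-\beta t/2}$. They have mean $1$.

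For $E\in(-2,2)$, the *bead chain* $\Theta_E=(\Theta^0,\dots,\Theta^K)$ of Najnudel and Virág [NV1] is defined as follows. The level $\Theta^0$ is the $\mathrm{Sine}_\beta$ process of intensity $\rho(E)$. Given $\Theta^k=\sum_a\delta_{t_a}$ and fresh weights $(\gamma_a)$, the level $\Theta^{k+1}$ consists of the solutions $w$ of
$$
\lim_{R\to\infty}\sum_{|t_a|\le R}\frac{\gamma_a}{t_a-w}=-\frac E2 . \tag{1}
$$
After dilation by $\sqrt{4-E^2}$, this is the limit in [Hu, Theorem 1.4].

### Previous results

*Minors.* Huang [Hu, Theorem 1.4] proved convergence to the bead chain under bounded fourth moments. In Remark 1.2 he suggested extensions to sparse and heavy-tailed matrices. Later work treats the edge [BCEHK] and Gaussian rows added to a given matrix [Hi]. To my knowledge, his assumption has not been weakened.

*One matrix with few moments.* Aggarwal [A] proved bulk universality for real matrices with $2+\epsilon$ moments. With only two moments, it was known for complex matrices having a Gaussian component [J]. Entries with $\alpha$-stable tails, $\alpha<2$, are treated in [ALY].

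*One sparse matrix.* Bulk universality for $G(N,p)$ was proved for $Np\ge N^\epsilon$ in [HLY], and recently for $Np\ge(\log N)^{2+\kappa}$ by Henheik and Knowles [HK]. For the different model of random regular graphs, see [BH, O, HHW].

### New results

Let $W$ be an $N\times N$ self-adjoint matrix over $\mathbb F$ with independent entries $W_{ij}$, $i\le j$. Their laws may depend on $N,i,j$. The basic hypothesis is the classical criterion for the central limit theorem.

**(G)** There is a positive sequence $\varepsilon_N\to0$ such that, with $\hat W_{ij}=W_{ij}1_{|W_{ij}|\le\varepsilon_N}$, the following quantities tend to $0$ uniformly in $i\neq j$:
$$
N\,\mathbb P(|W_{ij}|>\varepsilon_N),\quad N\,\mathbb E\hat W_{ij},\quad N\,\mathbb E|\hat W_{ij}|^2-1,\quad(\beta-1)N\,\mathbb E\hat W_{ij}^2,\quad \mathbb P(|W_{ii}|>\varepsilon_N).
$$

To include adjacency matrices we allow a mean. Let $\mathbf 1$ be the all-ones vector and $\mu=\mu_N$ a real number. We call $H=W+\mu\mathbf 1\mathbf 1^*$ *admissible* if (G) holds and one of the following holds:

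- $\mu=0$;
- $\mu\to0$, all $|W_{ij}|\le\varepsilon_N$, and $\mathbb EW_{ij}=0$ for $i\ne j$.

The second hypothesis excludes nearly empty rows. Here $W'$ is an independent copy of $W$.

**(A)** There are $c_*>2$ and $t_0$ such that, for large $N$, all $i\ne j$ and all $t_0\le t\le\sqrt N$,
$$
\tfrac N2\,\mathbb E\big[1-e^{-t|W_{ij}-W'_{ij}|^2}\big]\ge c_*\log t .
$$

Fix $K\ge0$. For $0\le k\le K$, let $H_k$ be the top-left corner of $H$ of size $N-K+k$. Put
$$
\Theta_{N,E}=\Big(\sum_{\lambda\in\operatorname{spec}H_k}\delta_{N(\lambda-E)}\Big)_{0\le k\le K}.
$$
Eigenvalues are counted with multiplicity, and measures carry the vague topology.

**Theorem 1 (every energy).** Let $H$ be admissible and satisfy (A). If $E_N\to E\in(-2,2)$, then $\Theta_{N,E_N}$ converges in law to $\Theta_E$.

**Theorem 2 (most energies).** Let $H$ be admissible. For every bounded continuous function $\Psi$,
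$$
\int_{-2}^2\big|\mathbb E\Psi(\Theta_{N,E})-\mathbb E\Psi(\Theta_E)\big|\,dE\longrightarrow0 .
$$

**Corollary 3.** Theorem 1 applies in the following cases. In (a) and (b), the diagonal entries $X_{ii}$ need only be tight.

(a) $H=X/\sqrt N$, where for $i\ne j$ we have $\mathbb EX_{ij}=0$, $\mathbb E|X_{ij}|^2=1$ and $(\beta-1)\mathbb EX_{ij}^2=0$, and the $|X_{ij}|^2$ are uniformly integrable. The last condition is automatic for a fixed entry law.

(b) $H=X/b_N$, where the $X_{ij}$, $i<j$, have a fixed centered real law, and the sum of $N$ independent copies divided by $b_N$ converges in law to $\mathcal N(0,1)$.

(c) $H$ is the adjacency matrix of $G(N,p)$ divided by $\sqrt d$, where $d=Np(1-p)\ge(1+\kappa)\log N$ for a fixed $\kappa>0$.

Theorem 2 applies to the matrix in (c) whenever $d\to\infty$.

Part (a) contains Huang's bulk theorem. For $K=0$, the corollary removes the extra moment in [A] for Wigner matrices, and it lowers the degree in [HK] to the connectivity threshold.

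If $Np=(1-\kappa)\log N$, the number of isolated vertices diverges, so the conclusion of Theorem 1 fails at $E=0$. Hence neither the constant $1$ in (c) nor the constant $2$ in (A) can be lowered, and Theorem 2 cannot hold at every energy.

As in [Hu], the conclusion is convergence in law, without a rate. Huang's edge theorem does not extend to this generality, because Tracy–Widom convergence essentially requires four moments [LY].

### Inputs and method

Apart from classical analysis and probability, we use two results.

**Theorem BH** (Bourgade–Huang [BH, Theorem 1.5], for $\beta=1,2$). Let $S$ be a random Herglotz function whose representing measure (see (2)) is a locally finite sum of unit point masses. Extend it by $S(\bar w)=\overline{S(w)}$. Suppose that each $S(w)$ has all moments, and that for all $n\ge1$ and all nonreal $w_1,\dots,w_n$,
$$
\mathbb E\Big[\Big(\tfrac{2-\beta}{\beta}S'(w_1)+S(w_1)^2+1\Big)\prod_{j\ge2}S(w_j)+\tfrac2\beta\sum_{j\ge2}\partial_{w_j}\frac{S(w_1)-S(w_j)}{w_1-w_j}\prod_{l\ne1,j}S(w_l)\Big]=0 .
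$$
Then the poles of $S$ form the $\mathrm{Sine}_\beta$ process of intensity $1/\pi$.

**Theorem NV** ([NV1, NV2]). The chain (1) is well defined, and each level is a $\mathrm{Sine}_\beta$ process of intensity $\rho(E)$. Its number of points in an interval of length $R$ has variance $O(\log(2+R))$.

The main work is to prove two local laws down to a large constant times the eigenvalue spacing (Sections 2–4). These determine the effect of adding one row (Section 5). We then derive the loop equations by removing and restoring a uniformly random row (Section 6). This avoids cumulant expansions, and hence higher moments.

Several ideas have precedents. The row step follows the plan of [Hu], and [Hi] also uses added rows to prove universality. Lemma 4 is a form of fluctuation averaging [EYY]. The induction on scales is in the spirit of [ESY, CMS]. The use of harmonicity in the energy was suggested by work on absolutely continuous spectrum on trees [ASW, AB].

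## 2. Preliminaries

Constants and $o(1)$ terms depend on the ensemble only through the rates in the definition of admissibility and the constants in (A). Deleting boundedly many rows and columns preserves admissibility, and preserves (A) with a slightly smaller $c_*$. Our estimates therefore hold uniformly for such minors.

Write $z=E+\mathrm i\eta\in\mathbb H$ and $\operatorname{av}_j=N^{-1}\sum_j$. Let $m_{sc}(z)\in\mathbb H$ solve $1+zm+m^2=0$, so that $|m_{sc}|\le1$. Its boundary value on $(-2,2)$ is $m_E=-E/2+\mathrm i\pi\rho(E)$, which has modulus $1$. The letter $J$ denotes a compact interval in $(-2,2)$. For $E\in J$ and $\eta\le1$, the function $m_{sc}$ is Lipschitz and $\Im m_{sc}$ is bounded below.

A *Herglotz function* is a holomorphic map $f:\mathbb H\to\overline{\mathbb H}$. It has a representation
$$
f(z)=c+c'z+\int\Big(\frac1{t-z}-\frac t{1+t^2}\Big)\nu(dt),\qquad\int\frac{\nu(dt)}{1+t^2}<\infty. \tag{2}
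$$
It satisfies $|f'|\le\Im f/\eta$. Consequently
$$
|f(E+\mathrm i\eta)|\le(\eta'/\eta)\,|f(E+\mathrm i\eta')|\qquad(\eta\le\eta'), \tag{3}
$$
and the same holds for $\Im f$. Likewise, the values of $|f|$ on a compact set are comparable, as are those of $\Im f$; we refer to this as Harnack's inequality. Thus random Herglotz functions that are tight at one point are tight for locally uniform convergence. Such convergence implies vague convergence of the measures $\nu$.

Let $G=(H-z)^{-1}$, $m=\operatorname{av}_jG_{jj}$ and $\Lambda=\operatorname{av}_j|G_{jj}-m_{sc}|$. Let $H^{(i)}$ be $H$ without row and column $i$. Denote its resolvent by $G^{(i)}$, with the convention $G^{(i)}_{ii}=0$. Let $\mathbb E_i$ and $\mathbb P_i$ integrate over row and column $i$.

Let $x$ be column $i$ of $W$ without its diagonal entry. Put $v=\mu\mathbf 1$ and $Q_i=(x+v)^*G^{(i)}(x+v)$. Then
$$
G_{ii}=-\frac1{z-H_{ii}+Q_i},\qquad\sum_j|G_{jj}-G^{(i)}_{jj}|\le\frac1\eta. \tag{4}
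$$
The first formula is Schur's. The second follows from $G_{jj}-G_{jj}^{(i)}=G_{ji}G_{ij}/G_{ii}$ and $GG^*=G^*G=\Im G/\eta$.

**Lemma 4.** Let $\varphi$ be $1$-Lipschitz on $\mathbb H$ with $|\varphi|\le R$, where $R\ge1$. For $\eta\le1$,
$$
\mathbb E\big|\operatorname{av}_i(1-\mathbb E_i)\varphi(G_{ii})\big|^2\le\frac{8R^2}{N\eta}.
$$

*Proof.* Put $Y_i=(1-\mathbb E_i)\varphi(G_{ii})$. For $i\ne j$, the variable $(1-\mathbb E_i)\varphi(G_{ii}^{(j)})$ is a function of $H^{(j)}$, so it is orthogonal to $Y_j$. Hence $|\mathbb EY_i\bar Y_j|\le4R\,\mathbb E|G_{ii}-G_{ii}^{(j)}|$. By (4), these terms sum to at most $4RN/\eta$. The terms with $i=j$ sum to at most $4R^2N$. ∎

By (G), outside an event of probability $o(1)$ we have
$$
x=\xi+x^0,\qquad\|x^0\|^2=o(1/N),\qquad|\xi_j|\le2\varepsilon_N,\qquad\mathbb E|\xi_j|^2=\frac{1+o(1)}N. \tag{5}
$$
Here $x^0$ is the mean of the truncated column, and the $\xi_j$ are independent and centered. If $\beta=2$, then also $\mathbb E\xi_j^2=o(1/N)$.

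**Lemma 5.** Uniformly in deterministic matrices $A$ and in $T\ge1$,
$$
\mathbb E\big[1\wedge|x^*Ax-N^{-1}\operatorname{Tr}A|\big]\le o(1)\,T+C\operatorname{av}_j(|A_{jj}|-T)_++C\|A\|_{HS}/N .
$$

*Proof.* Use (5). The terms containing $x^0$, and the sum $\sum_{j\ne k}\bar\xi_jA_{jk}\xi_k$, have $L^2$ norm at most $C\|A\|_{HS}/N$.

Write $A_{jj}=A_j'+A_j''$ with $|A_j'|\le T$ and $|A''_j|=(|A_{jj}|-T)_+$. The sum $\sum_jA_j'(|\xi_j|^2-1/N)$ has mean $o(1)T$ and variance at most $CT^2\varepsilon_N^2$. The same sum with $A_j''$ has $L^1$ norm at most $3\operatorname{av}_j|A_j''|$. ∎

**Lemma 6.** There is an event $\mathcal D$ of probability $1-o(1)$ on which, for all $i$, $|E|\le2$ and $\eta\le1$,
$$
\mathbb E_i|Q_i-x^*G^{(i)}x|\le|\mu|+C/(N\eta).
$$
Moreover, if $E_N\to E\in(-2,2)$, then $\Im\,v^*G^{(i)}(E_N+\mathrm i/N)v\to0$ in probability, uniformly in $i$.

*Proof.* We may assume $\mu\ne0$. We first show that the spectral measure of $W$ at $N^{-1/2}\mathbf 1$ converges in probability to $\rho$.

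The diagonal of $W$ has norm at most $\varepsilon_N$, so it can be deleted. Expand $N^{-1}\mathbf 1^*W^k\mathbf 1$ over walks. Only walks using every edge at least twice contribute to the mean. Those with $n$ vertices and $e$ edges contribute $O(N^{n-1-e}\varepsilon_N^{k-2e})$, and $n\le e+1$. So only trees with every edge used exactly twice survive. These walks are closed and give the Catalan numbers. The same count for pairs of walks sharing an edge bounds the variance by $O(1/N)$.

This proves the claim. The case $k=2$ shows that $\mathcal D=\{\|W\mathbf 1\|\le2\sqrt N\}$ has probability $1-o(1)$.

Put $\tau=\mathbf 1^*(W^{(i)}-z)^{-1}\mathbf 1$ and $r=v^*G^{(i)}v-\mu$. The rank-one formula gives $r=-1/(\mu^{-1}+\tau)$. By (3),
$$
|r(E+\mathrm i\eta)|\le\frac{\eta'}{\eta\,\Im\tau(E+\mathrm i\eta')}\qquad(\eta\le\eta'). \tag{6}
$$
On $\mathcal D$ we have $\|W^{(i)}\mathbf 1\|\le3\sqrt N$, so Jensen's inequality gives $\Im\tau(E+\mathrm i)\ge cN$. Thus $|r|\le C/(N\eta)$. Each of $x^*G^{(i)}v$ and $v^*G^{(i)}x$ has conditional second moment at most $2\Im r/(N\eta)$. This proves the first assertion.

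For the second, take $\eta=1/N$ and a fixed $\eta'$ in (6). The right side tends in probability to $\eta'/\Im m_{sc}(E+\mathrm i\eta')$. Now let $\eta'\to0$. ∎

**Lemma 7.** Fix $J$, $q\in(1,2]$, $B\ge1$ and $\delta>0$. For large $N$, all $E\in J$ and all $\eta\le1$,
$$
\mathbb P\Big(\mathcal D,\ \max_i\mathbb E_i|G_{ii}|^q\le B,\ \Lambda>\delta\Big)\le C(N\eta)^{-(q-1)/4}.
$$
In particular, $\Lambda\to0$ in probability when $\eta\le1$ is bounded away from $0$.

*Proof.* Choose a small $\theta>0$, and then $T\ge1$ with $BT^{1-q}\le\theta$. We may assume that $N$ and $N\eta$ are large in terms of these.

Consider the three functions
$$
\varphi(u)=u,\qquad\varphi(u)=(|u|-T)_+,\qquad\varphi(u)=|u-m_{sc}|-|m_{sc}|.
$$
Each is $1$-Lipschitz and vanishes at $0$. Composing it with the projection onto the disc of radius $R=(N\eta)^{1/4}$ changes it by at most $R^{1-q}|u|^q$.

Let $\mathcal A=\{\max_i\mathbb E_i|G_{ii}|^q\le B\}$. The event $\{\mathbb E_i|G_{ii}|^q\le B\}$ depends only on $H^{(i)}$, so $\mathbb E[1_{\mathcal A}|G_{ii}|^q]\le B$. Lemma 4 now gives
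$$
\mathbb E\big[1_{\mathcal A}|\operatorname{av}_i(1-\mathbb E_i)\varphi(G_{ii})|\big]\le3(N\eta)^{-1/4}+2BR^{1-q}.
$$
By Markov's inequality, it suffices to prove $\Lambda\le\delta$ for each realization in $\mathcal A\cap\mathcal D$ for which all three averages have modulus at most $\theta$.

Fix such a realization. Let $m_*$ be its value of $m$, treated as a constant under $\mathbb E_i$. Constants below do not depend on $\theta$. We have $|m_*|\le B+1$, and by (4),
$$
\operatorname{av}_j(|G_{jj}^{(i)}|-T)_+\le3\theta,\qquad\|G^{(i)}\|_{HS}^2/N^2\le C/(N\eta).
$$
By Lemmas 5 and 6, the error $e_i=Q_i-H_{ii}-m_*$ satisfies $\mathbb E_i(1\wedge|e_i|)\le C\theta$.

By (4), $1+(z+m_*)G_{ii}=-e_iG_{ii}$. This quantity is therefore bounded in modulus by $C(1+|G_{ii}|)(1\wedge|e_i|)$. With $\theta'=\theta^{1-1/q}$, Hölder's inequality gives
$$
\mathbb E_i|1+(z+m_*)G_{ii}|\le C\theta'. \tag{7}
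$$
Averaging over $i$ yields
$$
|m_*-m_{sc}|\,|m_*-1/m_{sc}|=|1+(z+m_*)m_*|\le C\theta'.
$$
Since $\Im m_*>0$ and $\Im(1/m_{sc})\le-c$, we get $|m_*-m_{sc}|\le C\theta'$. Insert this in (7) and use $z+m_{sc}=-1/m_{sc}$. This gives $\mathbb E_i|G_{ii}-m_{sc}|\le C\theta'$. Hence $\Lambda\le C\theta'+\theta\le\delta$ for small $\theta$.

The last assertion follows from $|G_{ii}|\le1/\eta$. ∎

To state the local laws, define
$$
\begin{aligned}
\mathcal E_{N,i}(E,y)&=\mathbb E\big[1\wedge\big(|m(E+\mathrm iy/N)-m_E|+|Q_i(E+\mathrm iy/N)-m_E|\big)\big],\\
\mathcal U_N(E,T)&=\mathbb E\big[1\wedge\operatorname{av}_j\big(\Im G_{jj}(E+\mathrm i/N)-T\big)_+\big].
\end{aligned}
$$

**Proposition 8.** Let $H$ be admissible.

(a) If (A) holds, then
$$
\lim_{y\to\infty}\limsup_N\max_i\sup_{E\in J}\mathcal E_{N,i}(E,y)=0,\qquad\lim_{T\to\infty}\limsup_N\sup_{E\in J}\mathcal U_N(E,T)=0 .
$$

(b) Without (A), both statements hold with $\sup_{E\in J}$ replaced by $\int_JdE$.

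## 3. The local law at every energy

**Lemma 9.** Assume (A) and fix $c_0\in(0,1]$. There are $\theta>0$, $\nu>2$ and $C$ such that the following holds for large $N$. Let $A$ be a matrix over $\mathbb F$ with $0\le A\le1/\eta$, and with $A_{jj}\ge c_0$ for at least $(1-\theta)N$ indices. Then $h=x+v$ satisfies
$$
\mathbb P(h^*Ah\le1/t)\le Ct^{-\nu}\qquad\text{for }1\le t\le\min(N\eta,\sqrt N).
$$

*Proof.* Choose $\theta\in(0,1)$ with $\nu:=c_*(1-\theta)^2>2$. Put $u=\kappa t$, where $\kappa\in(0,1]$ is a small constant chosen below. We may assume $c_0u\ge t_0$.

Let $\zeta$ be a standard Gaussian vector in $\mathbb F^{N-1}$, viewed as a real space. Put $y=\sqrt{2u}\,A^{1/2}\zeta$. Then $e^{-uh^*Ah}=\mathbb E_\zeta e^{\mathrm i\Re y^*h}$. Integrate over the independent coordinates of $h$, and apply $|\phi|\le e^{-(1-|\phi|^2)/2}$ to each characteristic function. This gives
$$
\mathbb Ee^{-uh^*Ah}\le\mathbb E_\zeta e^{-V(\zeta)^2},\qquad V(\zeta)^2=\sum_j\mathbb E_{\tilde x}\Big[1_{|\tilde x_j|\le1}\sin^2\big(\tfrac12\Re(\bar y_j\tilde x_j)\big)\Big],
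$$
where $\tilde x$ is the difference of two independent copies of $x$.

By (G), $\mathbb E(1\wedge|\tilde x_j|^2)\le C/N$. Minkowski's inequality shows that $V\ge0$ is $\sigma$-Lipschitz, with $\sigma^2\le Cu/(N\eta)\le C\kappa$. Fix $\kappa$ so that $2\sigma^2\le\theta$. By (A) and (G),
$$
\mathbb EV^2=\tfrac12\sum_j\mathbb E\big[1_{|\tilde x_j|\le1}\big(1-e^{-uA_{jj}|\tilde x_j|^2}\big)\big]\ge(1-\theta)c_*\log(c_0u)-1 .
$$

Let $M=\mathbb EV$. Gaussian concentration gives $M^2\ge\mathbb EV^2-\sigma^2$ and $\mathbb Ee^{\lambda(V-M)}\le e^{\lambda^2\sigma^2/2}$ for real $\lambda$. Since $V^2\ge M^2+2M(V-M)$,
$$
\mathbb Ee^{-V^2}\le e^{-(1-2\sigma^2)M^2}\le Ct^{-\nu}.
$$
Finally, $\mathbb P(h^*Ah\le1/t)\le e^\kappa\,\mathbb Ee^{-uh^*Ah}$. ∎

*Proof of Proposition 8(a).* Fix $E\in J$ and display only the dependence on $\eta$. Let $2c_0$ be a lower bound for $\Im m_{sc}$ on $J\times(0,1]$. Take $\theta,\nu$ from Lemma 9. Fix $1<q<\min(2,\nu/2)$ and $0<\delta\le c_0\theta/2$.

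We claim that, for a constant $B$, the following holds whenever $N\eta\ge1/\delta$:
$$
\Lambda(2^r\eta)\le\delta\ \text{ for all integers }r\ge1\text{ with }2^r\eta\le1\quad\Longrightarrow\quad\max_i\mathbb E_i|G_{ii}(\eta)|^q\le B. \tag{8}
$$

Let $r\ge1$. The event $|G_{ii}(\eta)|>4^r$ is empty unless $4^r<1/\eta$. In the latter case, $2^r\eta\le1$ and $2^r\le\min(N2^r\eta,\sqrt N)$. By (3) and (4), the event implies $\Im Q_i(2^r\eta)<2^{-r}$.

By (4) and the hypothesis of (8), $\operatorname{av}_j|G^{(i)}_{jj}-m_{sc}|\le2\delta$ at height $2^r\eta$. So Lemma 9 applies to $A=\Im G^{(i)}(2^r\eta)$. It gives
$$
\mathbb P_i\big(|G_{ii}(\eta)|>4^r\big)\le C2^{-r\nu}.
$$
Since $2q<\nu$, summing over $r$ proves (8).

Now fix $y\ge1/\delta$ and put $\eta_l=2^ly/N$. Let $\Omega$ be the event that $\mathcal D$ holds and that $\Lambda(\eta_l)\le\delta$ for all $l\ge0$ with $\eta_l\le1$. If this bound fails for some $l$, apply (8) and Lemma 7 at the largest such $l$. We obtain
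$$
\mathbb P(\Omega^c)\le o(1)+C_\delta\sum_{l\ge0}(2^ly)^{-(q-1)/4}\le o(1)+C_\delta'\,y^{-(q-1)/4}.
$$

On $\Omega$, at height $y/N$, we have $|m-m_E|\le\delta+o(1)$. Lemma 5 with $A=G^{(i)}$ and $T=1$, together with Lemma 6, gives
$$
\mathbb E_i(1\wedge|Q_i-m_E|)\le C(\delta+y^{-1/2})+o(1)\qquad\text{on }\Omega .
$$
Letting $N\to\infty$, then $y\to\infty$, then $\delta\to0$ proves the first limit.

By (8) and (3), $\mathbb E[1_\Omega|G_{jj}(1/N)|^q]\le By^q$. Hence $\mathcal U_N(E,T)\le\mathbb P(\Omega^c)+By^qT^{1-q}$, which proves the second limit. ∎

## 4. The local law at most energies

Without (A), the entries $G_{ii}$ need not have bounded moments. We use instead a one-sided inequality for a bounded holomorphic function of them.

For $\omega\in(0,1)$ and $u\in\overline{\mathbb H}$, put
$$
f(u)=\frac u{1-\mathrm i\omega u},\qquad\phi(u)=\frac{\Im u}{(1+\omega\Im u)^2}.
$$
Both functions are $1$-Lipschitz and bounded by $1/\omega$, and $|f(u)|\le|u|$. Since $-1/f=-1/u+\mathrm i\omega$ and $|1-\mathrm i\omega u|\ge1+\omega\Im u$, we have on $\mathbb H$
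$$
|f(u)|^2\,\Im(-1/u)\le\phi(u),\qquad\Im f(u)\le\phi(u)+\omega|f(u)|^2. \tag{9}
$$
Define $M(z)=\operatorname{av}_i|f(G_{ii})|^2$ and $b(z)=\operatorname{av}_i\phi(G_{ii})$.

**Lemma 10.** Fix $\omega\in(0,1)$ and $\theta>0$. For large $N$ and all $z\in\mathbb H$,
$$
\mathbb P\big(b(M-1)>\theta\big)\le C_{\omega,\theta}/(N\eta).
$$

*Proof.* If $\eta\ge1$, then $M\le1$. So we may assume that $\eta\le1$ and that $N\eta$ is large.

Put $A=\Im G^{(i)}$ and $b_i=\operatorname{av}_j\phi(G_{jj}^{(i)})$. By (4), $|b_i-b|\le1/(N\eta)$. For $T\ge1$, let $P$ be the coordinate projection onto $\{j:A_{jj}>T\}$, and let $A'=A-PAP$. Then $A'\le A$ and $0\le A'_{jj}\le T$. Moreover,
$$
N^{-1}\operatorname{Tr}A'\ge b_i-\frac1{\omega^2T},\qquad\|A'\|_{HS}^2\le2\sum_{j:A_{jj}\le T}(A^2)_{jj}\le\frac{2NT}\eta .
$$

If $\mu=0$, then $\Im Q_i\ge x^*A'x$. If $\mu\ne0$, then
$$
\Im Q_i\ge x^*A'x-\frac{|x^*Av|^2}{v^*Av},
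$$
and the last fraction has conditional mean at most $2/(N\eta)$. Since $\Im Q_i\ge0$ and $b_i\le1/\omega$, Lemma 5 gives
$$
\mathbb E_i(b_i-\Im Q_i)_+\le C_\omega\Big(\frac1T+o(1)T+\sqrt{\frac T{N\eta}}\Big).
$$
Take $T$ large, and then $N$ and $N\eta$ large, so that this is at most $\omega^2\theta/4$.

Because $\Im Q_i\le\Im(-1/G_{ii})$, inequality (9) yields
$$
b_i\,\mathbb E_i|f(G_{ii})|^2\le\mathbb E_i\phi(G_{ii})+\theta/4 .
$$
Replace $b_i$ by $b$, at a cost of at most $\theta/4$, and average over $i$. By Lemma 4 and Chebyshev's inequality, removing the two conditional expectations costs at most $\theta/2$, outside an event of probability $C_{\omega,\theta}/(N\eta)$. ∎

**Lemma 11.** If $\eta_N\to0$ and $N\eta_N\to\infty$, then
$$
\mathbb E\operatorname{av}_j\int_{\mathbb R}|\Im G_{jj}(E+\mathrm i\eta_N)-\pi\rho(E)|\,dE\to0 .
$$

*Proof.* Fix $J$. Put $c_1=\min_J\Im m_E$ and $\delta=c_1^2/16$. Let $\omega<\delta/4$ be small. Constants $C$ without a subscript depend only on $J$.

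Fix $E_0\in J$, write $m_0=m_{E_0}$, and define
$$
\alpha(z)=\operatorname{av}_i|f(G_{ii})-m_0|^2,\qquad\ell(z)=2-2\Re\big(\bar m_0\operatorname{av}_if(G_{ii})\big).
$$
The function $\ell$ is harmonic. Since $|m_0|=1$, we have $\alpha=\ell+M-1$.

If $\alpha\le\delta$, then $M\le2$, and (9) gives $b\ge c_1-\sqrt\delta-2\omega\ge c_1/2$. Call $z$ *good* if $b(M-1)\le\omega c_1/2$. At a good point,
$$
\alpha\le\delta\quad\Longrightarrow\quad\ell\ge\alpha-\omega. \tag{10}
$$
By Lemma 10, each $z$ is good with probability at least $1-C_\omega/(N\eta)$.

*An almost subharmonic function.* Choose a smooth $\chi$ with values in $[0,1]$, equal to $1$ on $[0,\delta/2]$ and to $0$ on $[\delta,\infty)$. Put
$$
\psi(t)=(1-4t/\delta)_+^3,\qquad U=\chi(\alpha)\psi(\ell).
$$
The function $U$ is $C^2$, and $0\le U\le C_\omega$. The functions $f(G_{ii})$ are bounded and holomorphic, so Cauchy's estimates bound the first and second derivatives of $U$ by $C_\omega/\eta$ and $C_\omega/\eta^2$.

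At a good point $\Delta U\ge0$, as the following three cases show.

- If $\alpha<\delta/2$, then $\Delta U=\psi''(\ell)|\nabla\ell|^2\ge0$.
- If $\alpha>\delta$, then $U$ vanishes nearby.
- If $\delta/2\le\alpha\le\delta$, then $\ell>\delta/4$ by (10), and again $U$ vanishes nearby.

Consequently $\Delta\mathbb EU\ge-C_\omega/(N\eta^3)$ on $\mathbb H$. Thus $\mathbb EU+C_\omega/(N\eta)$ is subharmonic, and it is bounded on $\{\eta\ge\eta_N\}$. At $z_0=E_0+\mathrm i(\omega+\eta_N)$ we obtain
$$
\mathbb EU(z_0)\le\int_{\mathbb R}\frac{\omega/\pi}{(E-E_0)^2+\omega^2}\,\mathbb EU(E+\mathrm i\eta_N)\,dE+o(1). \tag{11}
$$

*The two sides of (11).* We have $|f(m_{sc}(z_0))-m_0|\le C\omega+o(1)$, and $\Lambda(z_0)\to0$ in probability by Lemma 7. So the left side is at least $1-C\omega-o(1)$.

At a good point, (10) gives
$$
U\le\psi(\alpha-\omega)\le1-(1\wedge\alpha)+C\omega .
$$
Each point of height $\eta_N$ is good with probability $1-o(1)$, uniformly in $E$. The kernel in (11) has integral $1$, and it is at least $1/(2\pi\omega)$ for $|E-E_0|\le\omega$. Therefore
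$$
\limsup_N\int_{|E-E_0|\le\omega}\mathbb E\big[1\wedge\alpha(E+\mathrm i\eta_N)\big]\,dE\le C\omega^2 .
$$

*Conclusion.* If $|f(u)|\le2$, then $|u-f(u)|\le8\omega$. So for $E\in J$ with $|E-E_0|\le\omega$,
$$
\operatorname{av}_j(1\wedge|G_{jj}-m_E|)\le\sqrt{1\wedge\alpha}+C\omega .
$$
Apply Cauchy–Schwarz, and cover $J$ by $O(1/\omega)$ such intervals. This gives
$$
\limsup_N\int_J\mathbb E\operatorname{av}_j\big(1\wedge|G_{jj}(E+\mathrm i\eta_N)-m_E|\big)\,dE\le C\sqrt\omega .
$$
Let $\omega\to0$, and then let $J$ increase to $(-2,2)$. The same integral over $(-2,2)$ therefore tends to $0$.

If $F$ is the Stieltjes transform of a positive measure of mass $a$, then on any horizontal line
$$
\int_{\mathbb R}|\Im F-\pi\rho|=\pi(a-1)+2\int_{-2}^2(\pi\rho-\Im F)_+ . \tag{12}
$$
Since $\pi\rho\le1$, applying this to $F=G_{jj}$ finishes the proof. ∎

*Proof of Proposition 8(b).* By a diagonal argument, for the first limit it suffices to work at heights $\eta_N$ as in Lemma 11, with an arbitrary sequence of indices $i$.

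For $F$ as in (12), the function $\Re F(\cdot+\mathrm i\eta_N)$ is, up to sign, the Hilbert transform of $\Im F(\cdot+\mathrm i\eta_N)$. The same relation holds between $\Re m_E$ and $\pi\rho$. Kolmogorov's weak $L^1$ inequality therefore gives
$$
\big|\{E\in J:|F(E+\mathrm i\eta_N)-m_E|>t\}\big|\le\frac Ct\int_{\mathbb R}|\Im F(E+\mathrm i\eta_N)-\pi\rho(E)|\,dE. \tag{13}
$$
For $F=m$, the right side tends to $0$ in probability by Lemma 11.

Now take $F=x^*G^{(i)}x$. Its mass $\|x\|^2$ tends to $1$ in probability by Lemma 5. Apply Lemma 5 again, with $A=\Im G^{(i)}$ and $T=1$, noting that $\|A\|_{HS}^2\le\operatorname{Tr}A/\eta_N$. Together with (4) and Lemma 11, this gives
$$
\int_{-2}^2\mathbb E\big[1\wedge|\Im F-\pi\rho|\big]\,dE\to0 .
$$
By (12), the right side of (13) again tends to $0$ in probability. Lemma 6 lets us replace $F$ by $Q_i$. This proves the first limit.

For the second limit, fix $y\ge2$. Put $u(E)=\Im G_{jj}(E+\mathrm i/N)$ and $u_y(E)=\Im G_{jj}(E+\mathrm iy/N)$. Partition $\mathbb R$ into intervals $L$ of length $y/N$. Since $u_y$ is the Poisson integral of $u$ at height $(y-1)/N$, we have $\int_Lu\le C\int_Lu_y$.

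If $u>T$ somewhere on $L$, then (3) and Harnack's inequality give $u_y\ge cT/y$ throughout $L$. For $T\ge2y/c$, this implies $u_y\le2|u_y-\pi\rho|$ on $L$. For such $T$ we conclude that
$$
\int_{\mathbb R}(u-T)_+\le C\int_{\mathbb R}|u_y-\pi\rho|,
$$
with an absolute constant $C$. Average over $j$ and take expectations. Then let $N$, $T$ and $y$ tend to infinity in that order. The right side tends to $0$ by Lemma 11 and a diagonal argument. ∎

## 5. Adding one row

Let $I$ be an index, either deterministic or random and independent of $H$. Call a sequence $E_N\to E\in(-2,2)$ *regular for $(H,I)$* if the following two conditions hold. Expectations include the average over $I$.

- For some $y_k\to\infty$, we have $\lim_k\limsup_N\mathcal E_{N,I}(E_N,y_k)=0$.
- For both $H$ and $H^{(I)}$, we have $\lim_{T\to\infty}\limsup_N\mathcal U_N(E_N,T)=0$.

With $z=E_N+w/N$, define the following Herglotz functions of $w$:
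$$
s_N=N^{-1}\operatorname{Tr}G(z),\quad\tilde s_N=N^{-1}\operatorname{Tr}G^{(I)}(z),\quad\mathcal Q_N=Q_I(z),\quad g_N=G_{II}(z).
$$
Let $E_N+t_{a,N}/N$ be the eigenvalues of $H^{(I)}$, with orthonormal eigenvectors $\mathbf u_a$ over $\mathbb F$. Then
$$
\tilde s_N(w)=\sum_a\frac1{t_{a,N}-w},\qquad\mathcal Q_N(w)=\sum_a\frac{N|\mathbf u_a^*(x+v)|^2}{t_{a,N}-w},\qquad s_N=\tilde s_N+\frac{g_N'}{g_N}. \tag{14}
$$
The last identity is the logarithmic derivative of $G_{II}=\det(H^{(I)}-z)/\det(H-z)$.

We also use versions with independent Gamma weights:
$$
\mathcal Q_N^\circ=\sum_a\frac{\gamma_a}{t_{a,N}-w},\qquad g_N^\circ=-\frac1{E+\mathcal Q_N^\circ},\qquad s_N^\circ=\tilde s_N+\frac{(g_N^\circ)'}{g_N^\circ}.
$$

**Proposition 12.** Let $E_N$ be regular for $(H,I)$. Then $\tilde s_N$ and $s_N$ are tight.

Let $Z_N$ be a function of $(I,H^{(I)})$ with values in a Polish space, and suppose that $(Z_N,\tilde s_N)\Rightarrow(Z,\tilde s)$ along a subsequence. Then both $(Z_N,\tilde s_N,g_N,s_N)$ and $(Z_N,\tilde s_N,g_N^\circ,s_N^\circ)$ converge in law along it to $(Z,\tilde s,g,s)$, where
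$$
\mathcal Q=\tilde s+\sum_a\frac{\gamma_a-1}{t_a-w},\qquad g=-\frac1{E+\mathcal Q},\qquad s=\tilde s+\frac{g'}g. \tag{15}
$$
Here $\sum_a\delta_{t_a}$ is the representing measure of $\tilde s$, the sum is ordered by $|t_a|$, and $(\gamma_a)$ is independent of $(Z,\tilde s)$.

Moreover, $\tilde s(\mathrm iy_k)$, $g(\mathrm iy_k)$ and $s(\mathrm iy_k)$ tend to $m_E$ in probability.

*Proof.* By (4), $|s_N-\tilde s_N|\le1/\Im w$. So regularity and Harnack's inequality make $s_N$, $\tilde s_N$ and $\mathcal Q_N$ tight. Let $(Z,\tilde s,\mathcal Q)$ be any joint subsequential limit. Both $\tilde s(\mathrm iy_k)$ and $\mathcal Q(\mathrm iy_k)$ tend to $m_E$ in probability. The measure of $\tilde s$ is a vague limit of point configurations, hence a point configuration.

*The weights.* Fix $R$. The number of indices $a$ with $|t_{a,N}|\le R$ is tight. For these indices, with $A=\Im G^{(I)}(E_N+\mathrm i/N)$, the spectral theorem gives
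$$
N|\mathbf u_a(j)|^2\le(1+R^2)A_{jj},\qquad N|\mathbf u_a^*v|^2\le(1+R^2)\,v^*Av .
$$
By Lemma 6 and (5), $\sqrt N\mathbf u_a^*(x+v)-\sqrt N\mathbf u_a^*\xi\to0$ in probability. By the second regularity condition,
$$
\sum_j|\mathbf u_a(j)|^2\,1_{N|\mathbf u_a(j)|^2>1/\varepsilon_N}\to0
$$
in probability, uniformly over these $a$. The remaining summands of $\sqrt N\mathbf u_a^*\xi$ are bounded by $2\sqrt{\varepsilon_N}$. Thus Lindeberg's condition holds in probability, conditionally on $(I,H^{(I)})$.

By (5) and orthonormality, the conditional covariance matrix tends to the identity. For $\beta=2$, the pseudo-covariance tends to $0$. So these projections are conditionally asymptotically independent $\mathbb F$-Gaussians of variance $1$. The squared modulus of such a Gaussian has the law of $\gamma_a$. As $R$ is arbitrary, the measure of $\mathcal Q$ can be realized as $\sum_a\gamma_a\delta_{t_a}$, with $(\gamma_a)$ independent of $(Z,\tilde s)$.

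*The affine part.* Since $\sum_a(1+t_a^2)^{-1}<\infty$, the series $\sum_a(\gamma_a-1)t_a/(1+t_a^2)$ converges almost surely. By (2), the series in (15) converges too, and the two sides of the first identity in (15) differ by an affine function of $w$.

At $w=\mathrm iy$, the series has conditional variance $\frac2\beta\sum_a(t_a^2+y^2)^{-1}$, which tends to $0$ as $y\to\infty$. So the affine function tends to $0$ in probability along $\mathrm iy_k$. It therefore vanishes.

Since $\mathcal Q(\mathrm iy_k)\to m_E$, we have $\Im\mathcal Q>0$ on $\mathbb H$ almost surely. Convergence of $g_N$ and $s_N$ now follows from (4) and (14). The limit of $g(\mathrm iy_k)$ follows from $m_E=-1/(E+m_E)$.

Finally, $\mathcal Q_N^\circ(\mathrm iy)$ has conditional mean $\tilde s_N(\mathrm iy)$ and conditional variance $2\Im\tilde s_N(\mathrm iy)/(\beta y)$. Hence the same argument applies to $\mathcal Q_N^\circ$. ∎

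## 6. Loop equations from a random row

**Proposition 13.** Let $I$ be uniform, and let $E_N$ be regular for $(H,I)$. Then the poles of any subsequential limit $s$ of $s_N$ form the $\mathrm{Sine}_\beta$ process of intensity $\rho(E)$.

*Proof.* Pass to a further subsequence as in Proposition 12. Fix $w=u_1,u_2,\dots,u_n\in\mathbb H$ and put $u_{-l}=\bar u_l$.

For $F\in C^1(\mathbb C^n)$, let $\partial_lF$ and $\partial_{-l}F$ be the Wirtinger derivatives in the $l$-th variable and in its conjugate. These, and $F$ itself, are evaluated at $(s(u_1),\dots,s(u_n))$. Extend $s$ and $g$ to the lower half-plane by reflection, and define
$$
\mathcal L_F(s,g)=\Big[1+(E+s(w))g(w)+\big(\tfrac2\beta-1\big)g'(w)\Big]F+\frac2\beta\sum_{1\le|l|\le n}\partial_lF\;\partial_u\frac{g(w)-g(u)}{w-u}\Big|_{u=u_l}.
$$
Put $c=\Im m_E/2$, $y_*=12/c$ and $\mathcal B_y=\{|s(\mathrm iy)-m_E|<c\}$.

**Step 1: a moment bound.** We claim that
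$$
\sup_{y\ge y_*}\mathbb E\big[|g(\mathrm iy)|^21_{\mathcal B_y}\big]\le C, \tag{16}
$$
and that the same holds for $(s_N^\circ,g_N^\circ)$, uniformly in $N$.

Since $g_N^\circ$ is Herglotz, $|s_N^\circ-\tilde s_N|(\mathrm iy)\le1/y$. So the event for $s_N^\circ$ implies $\Im\tilde s_N(\mathrm iy)\ge c/2$, which does not involve the weights. In that case the numbers $p_a=y^2/(t_{a,N}^2+y^2)\in(0,1]$ have sum at least $cy/2$. Using $1+p_at\ge(1+t)^{p_a}$, we find for $t\ge0$ that
$$
\mathbb E_\gamma e^{-t\Im\mathcal Q_N^\circ(\mathrm iy)}=\prod_a\Big(1+\frac{2tp_a}{\beta y}\Big)^{-\beta/2}\le(1+t/y)^{-cy/4}\le(1+t/y_*)^{-3}.
$$
Integrating against $t\,dt$ bounds $\mathbb E_\gamma(\Im\mathcal Q_N^\circ(\mathrm iy))^{-2}$, and hence $\mathbb E_\gamma|g_N^\circ(\mathrm iy)|^2$. Fatou's lemma then gives (16).

**Step 2: integration by parts.** Suppose that $u_n=\mathrm iy$ with $y\ge y_*$. Let $F\in C_c^1$ be supported where its last variable is at distance less than $c$ from $m_E$. We show that $\mathbb E\mathcal L_F(s,g)=0$.

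We first work with the functions $\mathcal Q_N^\circ,g_N^\circ,s_N^\circ$, conditionally on $\tilde s_N$, and drop the decorations. Let
$$
D=\sum_a\frac{\gamma_a}{t_{a,N}-w}\,\partial_{\gamma_a}.
$$
Then $D\mathcal Q(u)=(\mathcal Q(w)-\mathcal Q(u))/(w-u)$ and $Dg(u)=g(u)^2D\mathcal Q(u)$. Also,
$$
g(w)g(u)\big(\mathcal Q(w)-\mathcal Q(u)\big)=g(w)-g(u).
$$
Since $s=\tilde s+(\log g)'$, it follows that
$$
Dg(w)=g'(w),\qquad g(w)\,Ds(u)=\partial_u\frac{g(w)-g(u)}{w-u}. \tag{17}
$$

At the point $w$ we have
$$
1+(E+s)g-g'=1+(E+\tilde s)g=-g\sum_a\frac{\gamma_a-1}{t_{a,N}-w}.
$$
Multiply by $F$ and use the Gamma identity $\mathbb E[(\gamma-1)\varphi(\gamma)]=\frac2\beta\mathbb E[\gamma\varphi'(\gamma)]$. This gives
$$
\mathbb E_\gamma\big[(1+(E+s)g-g')(w)\,F\big]=-\tfrac2\beta\,\mathbb E_\gamma D\big(g(w)F\big).
$$
The integration by parts is legitimate. For fixed $\tilde s_N$, all terms are bounded by $C(1+1/\sum_a\gamma_a)$, which is integrable for $N\ge4$, and the boundary terms vanish.

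By (17), the last display says that $\mathbb E_\gamma\mathcal L_F(s_N^\circ,g_N^\circ)=0$. Harnack's inequality and Cauchy's estimates give
$$
|\mathcal L_F(s,g)|\le C(1+|g(\mathrm iy)|)1_{\mathcal B_y}.
$$
So Step 1 provides uniform integrability, and we may let $N\to\infty$.

**Step 3: averaging over the row.** Since $I$ is uniform, for $u\in\mathbb H$ we have
$$
\mathbb E[T\wedge\Im g_N(u)\mid H]=\Im s_N(u)-\operatorname{av}_j\big(\Im G_{jj}(E_N+u/N)-T\big)_+ .
$$
Multiply by a bounded continuous nonnegative function of $s_N$ that vanishes when $|s_N(u)|$ is large. On its support, the last average is bounded. By regularity and Harnack's inequality, its contribution vanishes as $N\to\infty$ and then $T\to\infty$. Hence
$$
\mathbb E[\Im g(u)\mid s]=\Im s(u).
$$

On $\mathcal B_y$, the function $\mathbb E[g\mid s]-s$ is well defined and holomorphic, by (16) and Harnack's inequality. Its imaginary part vanishes, so it is a real constant $d$, possibly depending on $s$. Now
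$$
\mathbb E\big[|d|\,1_{\mathcal B_y\cap\mathcal B_{y_k}}\big]\le\mathbb E\big[|g(\mathrm iy_k)-s(\mathrm iy_k)|\,1_{\mathcal B_{y_k}}\big]\to0,
$$
because the last integrand is bounded in $L^2$ and tends to $0$ in probability. Since $\mathbb P(\mathcal B_{y_k})\to1$, we get $d=0$.

Thus $\mathbb E[g\mid s]=s$ on $\mathcal B_y$. As $\mathcal L_F$ is affine in $g$, Step 2 gives
$$
\mathbb E\mathcal L_F(s,s)=0 \tag{18}
$$
for the functions $F$ considered there.

**Step 4: removing the cutoffs.** Let $F\in C_c^1$ be arbitrary. Then $\mathcal L_F(s,s)$ is bounded. Apply (18) to $F\cdot\chi(s(\mathrm iy_k))$, where $\chi$ is smooth, equals $1$ near $m_E$, and is supported in the open disc of radius $c$ about $m_E$.

By (2), for $u=\pm\mathrm iy$,
$$
\Big|\partial_u\frac{s(w)-s(u)}{w-u}\Big|\le\frac{\Im s(\mathrm iy)}{y\,\Im w}.
$$
So the terms containing derivatives of $\chi$ are $O(1/y_k)$. Letting $k\to\infty$ proves (18) for all $F\in C_c^1$.

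Next suppose that $\mathbb E|s(w)|^r<\infty$ for an integer $r\ge0$. Take $n=1$ and
$$
F(\zeta)=\bar\zeta^{\,2}(1+|\zeta|^2)^{(r-3)/2}\chi_0(\zeta/R),
$$
where $\chi_0\ge0$ is a smooth compactly supported cutoff equal to $1$ near $0$. In (18), the term $s(w)^2F$ is nonnegative. All other terms are bounded by $C(1+|s(w)|)^r$, uniformly in $R\ge1$. Fatou's lemma gives $\mathbb E|s(w)|^{r+1}<\infty$.

By induction, all moments are finite. Dominated convergence then extends (18) to polynomials in the variables and their conjugates.

**Step 5: identification.** Put $\sigma=\pi\rho(E)$ and $S(w)=(s(w/\sigma)+E/2)/\sigma$. The measure of $S$ is the point configuration of $s$ dilated by $\sigma$. We have $1+Es+s^2=(s+E/2)^2+\sigma^2$. So (18), divided by $\sigma^2$, gives the equations of Theorem BH for $w_1\in\mathbb H$. Conjugation gives them for $\Im w_1<0$. Theorem BH completes the proof. ∎

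## 7. Proofs of the main results

Call $E_N$ *regular* if it is regular for $H_0$ with a uniform index, and for each $H_k$, $1\le k\le K$, with its last index. These matrices have size $N+O(1)$. Using their own size in place of $N$ rescales the microscopic functions by factors tending to $1$, which does not affect limits.

### Regular sequences give the bead chain

Let $E_N\to E$ be regular. By Proposition 12, the functions
$$
s_N^k(w)=N^{-1}\operatorname{Tr}(H_k-E_N-w/N)^{-1}
$$
are tight. Let $(s^0,\dots,s^K)$ be a subsequential limit. By Proposition 13, the poles of $s^0$ have the law of $\Theta^0$.

Suppose that the poles of $(s^0,\dots,s^k)$ have the law of $(\Theta^0,\dots,\Theta^k)$. By Theorem NV, the poles $t_a$ of $s^k$ form a $\mathrm{Sine}_\beta$ process; in particular they are distinct. By the variance bound and Borel–Cantelli, the numbers of poles in $[0,R]$ and in $[-R,0]$ are almost surely $\rho(E)R+O(R^{3/4})$ as $R\to\infty$. Summation by parts shows that
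$$
P(w)=\lim_{R\to\infty}\sum_{|t_a|\le R}\frac1{t_a-w}
$$
exists, and that $P(\mathrm iy)\to\mathrm i\pi\rho(E)$ as $y\to\infty$.

By (2), $s^k-P$ is affine. By Proposition 12, it tends to $-E/2$ in probability along a sequence $\mathrm iy_j\to\mathrm i\infty$. Hence $s^k=P-E/2$.

Apply Proposition 12 to the last row of $H_{k+1}$, with $Z_N=(s^0_N,\dots,s_N^k)$. It gives
$$
s^{k+1}=s^k-\frac{\mathcal Q'}{E+\mathcal Q},\qquad E+\mathcal Q(w)=\frac E2+\lim_{R\to\infty}\sum_{|t_a|\le R}\frac{\gamma_a}{t_a-w},
$$
with weights independent of $s^0,\dots,s^k$. In the first formula the poles at the points $t_a$ cancel. The remaining poles are the zeros of $E+\mathcal Q$, which are the solutions of (1).

By induction, $\Theta_{N,E_N}\Rightarrow\Theta_E$ for every regular sequence. The same argument works along subsequences of $N$.

### Proof of Theorem 1

By Proposition 8(a), every sequence $E_N\to E\in(-2,2)$ is regular. ∎

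### Proof of Theorem 2

Suppose the assertion fails. Then there are $J$, $\kappa>0$ and, along a subsequence, sets $B_N\subset J$ of measure at least $\kappa$ on which the integrand exceeds $\kappa$.

Let $e_{N,k}(E)$ be the sum of the finitely many quantities $\mathcal E(E,y_k)$ and $\mathcal U(E,T_k)$ occurring in the definition of regularity. By Proposition 8(b), we can choose $y_k,T_k\to\infty$ so that $\limsup_N\int_Je_{N,k}<4^{-k}$. If $k_N\to\infty$ slowly enough, then
$$
\int_J\sum_{k=1}^{k_N}2^ke_{N,k}\le1 .
$$
So there is $E_N\in B_N$ with $e_{N,k}(E_N)\le2^{-k}/\kappa$ for all $k\le k_N$.

Along a further subsequence $E_N\to E\in J$, and this sequence is regular. Thus $\mathbb E\Psi(\Theta_{N,E_N})\to\mathbb E\Psi(\Theta_E)$.

The map $E\mapsto\mathbb E\Psi(\Theta_E)$ is continuous, because Theorem 1 applies to Gaussian matrices along every convergent sequence of energies. Hence also $\mathbb E\Psi(\Theta_{E_N})\to\mathbb E\Psi(\Theta_E)$. This contradicts $E_N\in B_N$. ∎

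### Proof of Corollary 3

In (a) and (b), it suffices to check (G) with each fixed $\varepsilon>0$ in place of $\varepsilon_N$, and then let $\varepsilon_N$ decrease slowly. For (A) we use $1-e^{-u}\ge u/2$ on $[0,1]$. Write $\Phi(t)$ for the left side of (A).

(a) Uniform integrability gives (G). For $t\le\sqrt N$ and large $N$, it also gives
$$
\Phi(t)\ge\tfrac t4\,\mathbb E\big[|X_{ij}-X_{ij}'|^2;\ |X_{ij}-X_{ij}'|\le N^{1/4}\big]\ge t/4 .
$$

(b) Write $X$ for one entry, and let $L(r)=\mathbb E[X^2;|X|\le r]$. By the classical theory [F, XVII.5], $L$ is slowly varying, $NL(b_N)/b_N^2\to1$, and
$$
r^2\,\mathbb P(|X|>r)+r\,\mathbb E[|X|;|X|>r]=o(L(r)).
$$
This gives (G).

For $1\le t\le\sqrt N$, put $r=b_N/(2\sqrt t)$, which tends to infinity uniformly in $t$. For large $N$ we have $\mathbb E[(X-X')^2;\,|X|,|X'|\le r]\ge L(r)$. Potter's bound for slowly varying functions gives $L(r)\ge ct^{-1/2}L(b_N)$. Hence
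$$
\Phi(t)\ge\frac{NtL(r)}{4b_N^2}\ge c'\sqrt t .
$$

(c) If $d\to\infty$, the matrix is admissible with $\mu=p/\sqrt d$ and $\varepsilon_N=d^{-1/2}$. Here $\Phi(t)=d(1-e^{-t/d})$.

Suppose that $d\ge(1+\kappa)\log N$. Take $c_*=2+\kappa$, and choose $M$ with $(1+\kappa)(1-e^{-M})\ge c_*/2$. For $Md\le t\le\sqrt N$, we have $\Phi(t)\ge\frac{c_*}2\log N\ge c_*\log t$. For $t\le Md$, we have $\Phi(t)\ge t(1-e^{-M})/M$, which exceeds $c_*\log t$ once $t$ is larger than a constant. ∎
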